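\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Thin supports and the Brown--Shields conjecture]{Thin supports of series with small anti-analytic part, and the Brown--Shields conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kozma and Olevski\u\i{} found how small the anti-analytic part of a trigonometric null series can be. We show that a series with analytic part in the Smirnov class can have anti-analytic part arbitrarily close to $L^2$, and still be carried by an arbitrarily thin compact set. The construction disproves the Brown--Shields conjecture: an outer function $f$, smooth up to the boundary and with zero set of capacity zero, need not be cyclic in the Dirichlet space. We also find the exact regularity of $\log|f|$ that restores the conjecture. In particular it is true whenever $\log|f|\in L^p$ for some $p>1$.
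\end{abstract}
\maketitle

\section{Results}

Since Menshov it has been known that a nontrivial series
\begin{equation}\label{series}
\sum c(n)e^{int}
\end{equation}
can converge to zero outside a compact set of measure zero. By Privalov's theorem its anti-analytic part cannot be absent. Kozma and Olevski\u\i{} showed that this part can nevertheless lie in $L^2$ \cite{KO03}, or even in $C^\infty$, and they found the limit of its smoothness \cite{KO04,KO06}. They then asked what a small anti-analytic part says about the support. For a distribution, the negative coefficients alone bound the dimension of the support from below \cite{KO13}. See \cite{LP} for recent work on this asymmetry.

We say that (\ref{series}) is \emph{carried} by a compact set $K$ in the unit circle $\T$ if the functions $\sum_{n\ge0}c(n)z^n$ in $|z|<1$ and $-\sum_{n<0}c(n)z^n$ in $|z|>1$ continue each other analytically across $\T\setminus K$. The Abel means of the series then tend to zero off $K$.

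The analytic parts of the examples above lie outside the Smirnov class $N^+$, and this is unavoidable. If $|K|=0$, the anti-analytic part is in $L^2$ and the analytic part is in $N^+$, then the series is trivial by Smirnov's theorem. We show that after any weakening of the $L^2$ condition, no Hausdorff measure condition on $K$ saves uniqueness. Below, $h$ is increasing with $h(0+)=0$, and $\Lambda_h$ is the corresponding Hausdorff measure.

\begin{thm}\label{t1}
Let $0<w(n)\to\infty$. For every $h$ there are a compact set $K$ with $\Lambda_h(K)=0$ and a nontrivial series \eqref{series} carried by $K$, with analytic part in $N^+$, such that
\[
\sum_{n<0}\frac{|c(n)|^2}{w(|n|)}<\infty .
\]
\end{thm}

In view of \cite{KO13}, the positive coefficients here cannot in general have polynomial growth. For $h(t)=1/\log(1/t)$ the set $K$ has logarithmic capacity zero. Taking also $w(n)=n$, we get a negative answer to the question of Hedenmalm and Shields \cite{HS} whether every compact set of capacity zero is ``Bergman--Smirnov exceptional''.

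Theorem \ref{t1} is dual to a statement on cyclic vectors. Call $w$ a \emph{regular weight} if $w(t)=\exp\lambda(\log t)$ for $t\ge1$, where $\lambda$ is concave, increasing and unbounded, and $0\le\lambda(x)\le x$. Let $H_w$ be the space of analytic functions in the disc with
\[
\|F\|_w^2=\sum_{n\ge0}w(n+1)|\widehat F(n)|^2<\infty .
\]
The weight $w(t)=t$ gives the Dirichlet space $\D$. Let $[f]$ be the closure of the polynomial multiples of $f$. The function $f$ is \emph{cyclic} if $[f]$ is the whole space, that is, if $1\in[f]$. Let $Z(f)\subset\T$ be the set where $f$ has radial limit zero. Brown and Shields \cite{BS} proved in 1984 that a cyclic $f\in\D$ is outer and that $Z(f)$ has (outer, logarithmic) capacity zero. They conjectured the converse; see \cite[Chapter 9]{EKMR}.

\begin{thm}\label{t2}
For every regular weight $w$ and every $h$ there is a non-cyclic outer function $f\in H_w$, continuous in the closed disc, with $\Lambda_h(Z(f))=0$. If $w(t)=t^\alpha$, $0<\alpha\le1$, then $f$ can be taken $C^\infty$ in the closed disc. In particular, the Brown--Shields conjecture is false.
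\end{thm}

Every compact set of capacity zero is the zero set of some continuous cyclic function in $\D$ \cite{BC}. So two outer functions in $\D$ can have the same zeros while only one of them is cyclic. This is a one-sided counterpart of the theorem of Lev and Olevski\u\i{} on translates in $\ell^p$ \cite{LO}.

The failure is caused by concentration of $\log^-|f|$, and one can say exactly how much concentration is needed. Consider the condition
\begin{equation}\label{mass}
\int_I\log^-|f|\le C\omega(|I|)\quad\text{for all arcs }I,
\end{equation}
where $\omega>0$ is nondecreasing and $\omega(t)/t$ is nonincreasing.

\begin{thm}\label{t3}
Suppose that $\omega(t)$ is not $O(t^\delta)$ for any $\delta>0$. Then there is a non-cyclic outer function $f\in\D$, continuous in the closed disc, which satisfies \eqref{mass} and has $Z(f)$ of capacity zero.
\end{thm}

For all other $\omega$ the conjecture holds.

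\begin{thm}\label{t4}
Let $f\in\D$ be outer and satisfy \eqref{mass} with $\omega(t)=t^\delta$, $\delta>0$. If $Z(f)$ has capacity zero, then $f$ is cyclic.
\end{thm}

By H\"older's inequality this covers all outer $f\in\D$ with $\log|f|\in L^p$, $p>1$. The conjecture was known for continuous $f$ with countable zero set \cite{HS}. It was also known when the closed set of points near which $f$ is not bounded below satisfies a quantitative thinness condition \cite{EKR06,EKR09}. Theorem \ref{t4} assumes neither continuity nor any property of $Z(f)$ beyond the necessary one. We do not obtain a description of all cyclic vectors.

As in \cite{KO04}, our function is the exponential of an analytic function with singularities on a Cantor set, and the proof rests on a balance between scales. There the set is thick and the exponential is not outer. Here the set is thin, but each generation fills the preceding one with an enormous number of evenly spaced arcs. A function that is very small on these arcs has a rapidly turning argument between them. If its norm is bounded, it must therefore be small on the whole preceding generation. In this way smallness travels from arbitrarily fine scales up to the whole circle. The link between the modulus and the Dirichlet integral goes back to Carleson's formula \cite{C60}.

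\section{Construction}\label{constr}

Lebesgue measure on $\T$ is normalized to have mass $1$. The letters $c,C$ denote positive constants. For a closed dyadic arc $Q$ we write $|Q|=2^{-n(Q)}$, we denote its parent by $Q^-$ and its initial point by $p_Q$, and we put
\[
k_Q(z)=\frac{100|Q|}{1+|Q|-\bar p_Qz}.
\]
In the closed disc the denominator has real part at least $|Q|$ and modulus at least $|z-p_Q|$. Hence
\begin{gather}
\operatorname{Re}k_Q\ge0,\qquad \operatorname{Re}k_Q(z)\ge1\quad\text{if }\dist(z,Q)\le|Q|,\label{k1}\\
|k_Q^{(i)}(z)|\le \frac{C_i|Q|}{(|Q|+|z-p_Q|)^{i+1}},\qquad 0<k_Q(0)\le100|Q|.\label{k2}
\end{gather}
If $a(Q)\ge0$ and $\sum a(Q)|Q|<\infty$, then $\exp(-\sum a(Q)k_Q)$ is an outer function bounded by $1$. Functions of this kind are familiar from the work of Carleson on boundary zeros \cite{C52}.

Fix a regular weight $w$, and put $w(t)=1$ for $t<1$. Note that $w(t)/t$ is nonincreasing and $w(t^{1/8})\ge w(t)^{1/8}$. We choose negative powers of two $s_1>r_1>s_2>r_2>\dots$, and write $\lambda_j=\log w(1/s_j)$. Let $S_0=\T$, and take $s_1$ so small that $\lambda_1$ exceeds a large absolute constant.

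Given $S_{j-1}$ and $s_j$, cut $S_{j-1}$ into dyadic arcs of length $s_j$. We call them \emph{cells}, and denote their number by $N_j$. In each cell keep the initial arc of length $r_j$, and let $S_j$ be the union of the arcs kept. Here $r_j$ is so small that
\begin{equation}\label{choice}
N_jh(r_j)\le1/j,\qquad s_j/r_j\ge100\big(\lambda_j+\log(1/r_j)\big).
\end{equation}
Let $s_{j+1}$ be the largest power of two for which $\lambda_{j+1}\ge s_j/r_j$. Then
\begin{equation}\label{balance}
s_j/r_j\le\lambda_{j+1}\le2s_j/r_j,\qquad s_{j+1}\le e^{-\lambda_{j+1}}<r_j .
\end{equation}
The set $K=\bigcap S_j$ has $\Lambda_h(K)=0$. Also $|S_j|=|S_{j-1}|r_j/s_j\le|S_{j-1}|/100$.

Let $\mathcal T$ consist of all dyadic arcs $Q\ne\T$ that contain one of the arcs kept at some step. The initial points of these arcs belong to $K$. Define
\[
a(Q)=6\log\frac{w(1/|Q|)}{w(1/|Q^-|)}\in[0,6],\qquad U=\sum_{Q\in\mathcal T}a(Q)k_Q,\qquad f=e^{-U}.
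\]
We check that $\sum_{\mathcal T}a(Q)|Q|<\infty$. The arcs with $r_j\le|Q|<s_j$ contribute at most $6|S_{j-1}|$. The arcs with $s_{j+1}\le|Q|<r_j$ contribute at most $6\lambda_{j+1}|S_j|$, which is at most $12|S_{j-1}|$ by (\ref{balance}). So the sum converges, and $f$ is outer.

\section{Estimates}

\subsection{Smoothness}
Write $d(z)=\dist(z,K)$. Apply (\ref{k1}) to a chain of arcs of $\mathcal T$ containing the point of $K$ nearest to $z$, and apply (\ref{k2}) to all arcs. This gives
\begin{equation}\label{size}
|f(z)|\le Cw(1/d(z))^{-6},\qquad |U^{(i)}(z)|\le C_id(z)^{-i-1}\qquad(|z|\le1).
\end{equation}
So $f$ is continuous in the closed disc and $Z(f)=K$. The poles of the $k_Q$ accumulate only on $K$, so $f$ is analytic and nonzero near every point of $\T\setminus K$.

We claim that
\begin{equation}\label{radial}
|f(\zeta)-f((1-t)\zeta)|\le Cw(1/t)^{-3/4}\qquad(\zeta\in\T,\ 0<t\le1).
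\end{equation}
If $d(\zeta)\le2t^{1/8}$, both values obey this bound by (\ref{size}). Otherwise $|f'|\le Ct^{-1/4}$ on the segment joining the two points, and $t\le 1/w(1/t)$ gives the claim.

Taking $t=1/n$ we get $\sum_{m\ge n}|\widehat f(m)|^2\le Cw(n)^{-3/2}$. Grouping the indices according to $2^k\le w(m)<2^{k+1}$, we conclude that $f\in H_w$. This deduction applies to any function in the disc algebra that satisfies (\ref{radial}).

If $w(t)=t^\alpha$, multiply $a(Q)$ by a factor $\ge 1$ that tends to infinity with $n(Q)$, so slowly that $\sum a(Q)|Q|$ still converges. Then (\ref{size}) still holds, and $|f|\le C_Nd^N$ for every $N$. Hence all derivatives of $f$ are bounded.

\subsection{Propagation of smallness}

\begin{lem}\label{jensen}
Let $F\in H^2$ and $|z|<1$, and let $X$ be the Poisson integral of $|F|^2$ at $z$. Let $A$ be an arc of harmonic measure $\eta\in(0,1)$ at $z$, and let $\mu$ be the mean of $|F|^2$ over $A$ with respect to harmonic measure. Then
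\[
|F(z)|^2\le(e\mu)^\eta X^{1-\eta}.
\]
\end{lem}

\begin{proof}
The number $\log|F(z)|^2$ does not exceed the Poisson integral of $\log|F|^2$. By Jensen's inequality on $A$ and on its complement, this integral is at most $\eta\log\mu+(1-\eta)\log\frac X{1-\eta}$. Finally, $-(1-\eta)\log(1-\eta)\le\eta$.
\end{proof}

Let $F=Pf$, where $P$ is a polynomial, and assume $\|F\|_w\le2$. We prove that
\begin{equation}\label{claim}
\int_{S_j}|F|^2\le e^{-\lambda_{j+1}/2}\qquad\text{for all }j\ge0 .
\end{equation}
On $S_j$ we have $d\le2\pi s_{j+1}$. So (\ref{size}) gives (\ref{claim}) for all $j$ larger than some index depending on $P$. It remains to pass from $j\ge1$ to $j-1$. In this step the constants are absolute.

Let $z=(1-s_j)\zeta$ with $\zeta\in S_{j-1}$, and let $A$ be the arc kept in the cell of $\zeta$. On that cell the Poisson kernel at $z$ is comparable to $1/s_j$. So by (\ref{choice}), (\ref{balance}) and (\ref{claim}), in the notation of the lemma,
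\[
\eta\ge\frac{cr_j}{s_j}\ge\frac c{\lambda_{j+1}},\qquad \mu\le\frac{C}{r_j}e^{-\lambda_{j+1}/2}\le Ce^{-0.49\lambda_{j+1}} .
\]
If $X(z)\ge e^{-\lambda_{j+1}/4}$, then $e\mu/X(z)\le e^{-\lambda_{j+1}/5}$, and the lemma gives $|F(z)|^2\le e^{-c}X(z)$. Since always $|F(z)|^2\le X(z)$, in either case
\begin{equation}\label{gap}
X(z)\le C\big(X(z)-|F(z)|^2\big)+e^{-\lambda_{j+1}/4}.
\end{equation}
The left side is at least $c$ times the mean of $|F|^2$ over the cell. The integral of $X(z)-|F(z)|^2$ over all $\zeta\in\T$ equals
\[
\sum|\widehat F(n)|^2\big(1-(1-s_j)^{2n}\big)\le\sum|\widehat F(n)|^2\min(1,2ns_j)\le\frac{2\|F\|_w^2}{w(1/s_j)} .
\]
Integrating (\ref{gap}) over $S_{j-1}$, we therefore get
\[
\int_{S_{j-1}}|F|^2\le C\big(e^{-\lambda_j}+e^{-\lambda_{j+1}/4}\big)\le e^{-\lambda_j/2}.
\]
This proves (\ref{claim}).

For $j=0$ it says that $\|F\|_2\le e^{-\lambda_1/4}<1/2$. So every polynomial multiple of $f$ is at distance at least $1/2$ from $1$ in $H_w$. Theorem \ref{t2} is proved.\qed

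\subsection{The series}
A positive sequence tending to infinity is bounded below by a constant multiple of a regular weight. So in Theorem \ref{t1} we may assume that $w$ is regular. We use the continuation of the resolvent, as in \cite{HS}.

Let $L\neq0$ be a bounded functional on $H_w$ that vanishes on $[f]$. Put $c(-n-1)=L(z^n)$ for $n\ge0$. These numbers are not all zero, and $\sum_{n<0}|c(n)|^2/w(|n|)<\infty$. Let $\Omega$ be the union of the disc and a neighbourhood of $\T\setminus K$ in which $f$ is analytic and nonzero. For $\zeta\in\Omega$ put
\[
q_\zeta(z)=\frac{f(z)-f(\zeta)}{z-\zeta},\qquad G(\zeta)=-\frac{L(q_\zeta)}{f(\zeta)} .
\]
Since $f$ is analytic near $\zeta$, the function $q_\zeta$ satisfies (\ref{radial}), locally uniformly in $\zeta$. Hence $q_\zeta$ is locally bounded in $H_w$. Its Taylor coefficients are analytic in $\zeta$, so $G$ is analytic in $\Omega$. If $|\zeta|>1$, then $f/(z-\zeta)\in[f]$, and so
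\[
G(\zeta)=L\Big(\frac1{z-\zeta}\Big)=-\sum_{n<0}c(n)\zeta^n .
\]
Define $c(n)$ for $n\ge0$ as the Taylor coefficients of $G$ at $0$. The resulting series is carried by $K$.

The backward shift $V$ is a contraction of $H_w$, and $q_\zeta=\sum_{k\ge0}\zeta^kV^{k+1}f$ for $|\zeta|<1$. By von Neumann's inequality, $|L(P(V)Vf)|\le C\|P\|_\infty$ for all polynomials $P$. So the numbers $L(V^{k+1}f)$ are the moments of a finite measure on $\T$. Thus $L(q_\zeta)$ is a Cauchy integral of a measure, and belongs to $H^{1/2}\subset N^+$. Since $f$ is outer, $G\in N^+$. Theorem \ref{t1} is proved.\qed

\section{Capacity}

Here we prove Theorem \ref{t4}. We may assume $\delta\le1$. We write $\|F'\|$ for the norm in $L^2$ of area measure on the disc. For a function $\psi$ on the tree of dyadic arcs, put
\[
\E(\psi)=\sum_{Q\ne\T}|\psi(Q^-)-\psi(Q)|^2 .
\]
We use the following known facts; see also \cite{EKMR}.

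\begin{enumerate}
\item[(a)] If $f,F\in\D$ and $|F|\le|f|$ in the disc, then $F\in[f]$ (Richter and Sundberg \cite{RS}).
\item[(b)] If $f\in\D$ is outer, the outer function with boundary modulus $\min(|f|,1)$ is in $\D$. This follows from Carleson's formula \cite{C60}.
\item[(c)] The Douglas integral $I(g)=\iint|g(x)-g(y)|^2|x-y|^{-2}$ is finite for $g\in\D$. If $Z\subset\T$ has capacity zero, there is $g\ge0$ in $L^2(\T)$ with $I(g)<\infty$ such that, for every $M$, $g\ge M$ a.e.\ in some neighbourhood of $Z$.
\end{enumerate}

\subsection{From the tree to the disc}

\begin{lem}\label{convert}
Let $\psi>0$ be nonincreasing along branches, with $\psi(\T)=1$ and with $\psi(Q)\ne\psi(Q^-)$ for only finitely many $Q$. Assume that
\begin{equation}\label{slow}
\psi(R)\le C_0(|R|/|Q|)^{1/4}\psi(Q)\qquad(Q\subset R).
\end{equation}
Put $a(Q)=\log(\psi(Q^-)/\psi(Q))$ and $\varphi=\exp(-\sum a(Q)k_Q)$. Then $|\varphi(z)|\le\psi(Q)$ whenever $\dist(z,Q)\le|Q|$, and
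\[
\|\varphi'\|+\log\frac1{\varphi(0)}\le C\E(\psi)^{1/2},
\]
where $C$ depends only on $C_0$.
\end{lem}

\begin{proof}
The first assertion follows from (\ref{k1}), applied to $Q$ and its ancestors. For arbitrary $z$ and $Q$, let $R$ be the smallest dyadic arc containing $Q$ with $\dist(z,R)\le|R|$. Then $|R|\le2(|Q|+|z-p_Q|)$ and $|\varphi(z)|\le\psi(R)$. Put $x_Q=\psi(Q^-)-\psi(Q)$, so that $\psi(Q)a(Q)\le x_Q$. By (\ref{slow}) and (\ref{k2}),
\[
|\varphi'(z)|\le C\sum x_Qb_Q(z),\qquad b_Q(z)=|Q|^{3/4}(|Q|+|z-p_Q|)^{-7/4}.
\]

Fix the depth $n$, and let $X_n^2=\sum_{n(Q)=n}x_Q^2$. On the circle $|z|=1-t$ we have
\[
\sum_{n(Q)=n}b_Q\le C2^{n/4}(2^{-n}+t)^{-3/4},\qquad \int_\T b_Q\le C2^{-3n/4}(2^{-n}+t)^{-3/4}.
\]
By the Cauchy--Schwarz inequality, for $2^{-k-1}\le t\le2^{-k}$ the terms of depth $n$ have $L^2$ norm at most $CX_n2^{k/2}2^{-|k-n|/4}$ on this circle. Hence
\[
\|\varphi'\|^2\le C\sum_k\Big(\sum_nX_n2^{-|k-n|/4}\Big)^2\le C\E(\psi).
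\]
Finally, $\psi(Q)\ge|Q|^{1/4}/C_0$ and $\sum|Q|^{3/2}<\infty$. Therefore
\[
\log\frac1{\varphi(0)}\le C\sum x_Q|Q|^{3/4}\le C\E(\psi)^{1/2}.\qedhere
\]
\end{proof}

We need a function on the tree that becomes very small along one branch and has little energy. For an integer $\ell\ge16$ and a dyadic arc $A$ with $n(A)\ge3\ell$, put
\[
\theta_{A,\ell}(Q)=\min\Big\{1,\ \frac{16}\ell\log\big(1+e^{(2\ell-k)/16}\big)\Big\},
\]
where $k$ is the minimum of $3\ell$ and the depth of the smallest dyadic arc containing both $Q$ and $A$. This function changes only at the arcs containing $A$ with depth in $(\ell,3\ell]$. At each of them it decreases by at most $1/\ell$, and its logarithm decreases by at most $1/16$. Consequently
\begin{equation}\label{theta}
\E(\theta_{A,\ell})\le2/\ell,\qquad \theta_{A,\ell}(R)\le(|R|/|Q|)^{1/8}\theta_{A,\ell}(Q)\quad(Q\subset R).
\end{equation}
At the arc of depth $3\ell$ containing $A$, its value is at most $2^{-\ell/12}$.

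\subsection{A cover}
From here to the end of the section, constants may depend on $\delta$ and $f$. The recursion in the next proof is a truncation of the usual one for the conductance of a tree; compare \cite{L}.

\begin{lem}\label{cover}
Let $\mathcal A$ be a finite family of nonoverlapping dyadic arcs. Suppose that some real $\psi_0$ has $\psi_0(\T)=1$, vanishes on $\mathcal A$, and has $\E(\psi_0)\le\kappa$, with $\kappa$ sufficiently small. Then $\bigcup\mathcal A$ is covered by a finite family $\mathcal B$ of nonoverlapping dyadic arcs with
\begin{equation}\label{count}
\sum_{B\in\mathcal B}|B|^{\delta/2}\le C\kappa .
\end{equation}
Moreover, there is $\varphi$, analytic in the closed disc, such that $|\varphi|\le1$, $\varphi(0)\ge e^{-C\sqrt\kappa}$, $\|\varphi'\|\le C\sqrt\kappa$, and
\begin{equation}\label{kill}
|\varphi(z)|\le|B|^3\quad\text{if }B\in\mathcal B\text{ and }\dist(z,B)\le|B|^{\delta/2}.
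\end{equation}
\end{lem}

\begin{proof}
Put $\gamma(Q)=0$ if $Q$ contains no arc of $\mathcal A$, and $\gamma(Q)=1/(n(Q)+1)$ if $Q\in\mathcal A$. For the remaining arcs define recursively
\[
\gamma(Q)=\min\Big\{\frac1{n(Q)+1},\ \sum_{Q'}\frac{\gamma(Q')}{1+\gamma(Q')}\Big\},
\]
where $Q'$ runs over the two children of $Q$. We have
\begin{equation}\label{ohm}
\min_y\big((x-y)^2+\gamma y^2\big)=\frac{\gamma x^2}{1+\gamma},\quad\text{attained at }y=\frac x{1+\gamma}.
\end{equation}
By induction from the leaves, $\gamma(Q)\psi_0(Q)^2$ does not exceed the part of $\E(\psi_0)$ that comes from arcs strictly inside $Q$. So $\gamma(\T)\le\kappa<1$.

Let $\mathcal B$ consist of the maximal arcs with $\gamma(Q)=1/(n(Q)+1)$. They cover $\bigcup\mathcal A$. Put $\psi(\T)=1$. Put $\psi(Q)=\psi(Q^-)$ if $Q$ is strictly inside an arc of $\mathcal B$, and $\psi(Q)=\psi(Q^-)/(1+\gamma(Q))$ otherwise. The equality case of (\ref{ohm}) gives
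\begin{equation}\label{energy}
\E(\psi)+\sum_{B\in\mathcal B}\frac{\psi(B)^2}{n(B)+1}=\gamma(\T)\le\kappa .
\end{equation}
Since $\gamma(Q)\le1/(n(Q)+1)$, we also have
\begin{equation}\label{ratio}
\frac{\psi(R)}{\psi(Q)}\le\frac{n(Q)+2}{n(R)+2}\le C(|R|/|Q|)^{1/8}\qquad(Q\subset R).
\end{equation}
In particular $\psi(B)\ge2/(n(B)+2)$. So (\ref{energy}) gives $\sum(n(B)+2)^{-3}\le\kappa$. This implies (\ref{count}). It also shows that $\ell_B=\lfloor\delta n(B)/6\rfloor\ge16$ for all $B\in\mathcal B$ when $\kappa$ is small.

Put $\widetilde\psi=\psi\cdot\min_B\theta_{B,\ell_B}$. By (\ref{theta}) and (\ref{ratio}) it satisfies (\ref{slow}). A decrement of the minimum is at most the largest decrement of the individual functions. At the arcs where $\theta_{B,\ell_B}$ changes, $\psi\le C\psi(B)$ by (\ref{ratio}). Hence, by (\ref{energy}),
\[
\E(\widetilde\psi)\le2\E(\psi)+C\sum_B\frac{\psi(B)^2}{\ell_B}\le C\kappa .
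\]
Apply Lemma \ref{convert} to $\widetilde\psi$. The ancestor of $B$ of depth $3\ell_B$ has length at least $|B|^{\delta/2}$. So, on the set described in (\ref{kill}), the resulting function has modulus at most $2^{-\ell_B/12}\le|B|^{\delta/100}$. A fixed power of it is the required $\varphi$.
\end{proof}

\subsection{Localization}
Let $u=\log^-|f|$. By (b), the outer function $f_0$ with modulus $e^{-u}$ and $f_0(0)>0$ is in $\D$. The derivative estimate in the next proof follows a method of Korenblum, used also in \cite{EKR09}.

\begin{lem}\label{local}
For every dyadic arc $B\ne\T$ there is $g_B\in\D$ such that $|g_B|\le1$, $|g_B|\le|f|$ a.e.\ on $B$, $g_B(0)\ge\exp(-C|B|^\delta)$, and
\[
\|g_B'\|\le C|B|^{-2},\qquad |g_B'(z)|\le C|B|^\delta\dist(z,B)^{-2}.
\]
\end{lem}

\begin{proof}
Let $f_B$ be the outer function with $f_B(0)>0$ whose modulus is $e^{-u}$ on $B$ and $1$ elsewhere. Let $\rho$ be the distance from $z$ to the nearer endpoint of $B$. We claim that
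\begin{equation}\label{kor}
|f_B'(z)|\le C\big(|f_0'(z)|+\rho^{-2}\big).
\end{equation}
If $1-|z|\ge\rho^2$, this follows from $|f_B|\le1$. Suppose $1-|z|<\rho^2$. The point $z$ is at distance at least $\rho$ from one of the sets $B$ and $\T\setminus B$. In the first case the Herglotz formula gives $|f_B'(z)|\le2\|u\|_1\rho^{-2}$. In the second case it gives, for $g=f_0/f_B$,
\[
|g'(z)/g(z)|\le2\|u\|_1\rho^{-2},\qquad \log\frac1{|g(z)|}\le2(1-|z|)\rho^{-2}\|u\|_1\le C .
\]
As $f_B'=f_0'/g-f_Bg'/g$, the claim follows.

For an endpoint $p$ of $B$ put $e_p(z)=(1-\bar pz)/(1+|B|-\bar pz)$. Then
\[
|e_p|\le\min\Big(1,\frac{|z-p|}{|B|}\Big),\qquad |e_p'|\le\min\Big(\frac1{|B|},\frac{|B|}{|z-p|^2}\Big).
\]
Let $g_B=f_Be_p^2e_q^2$, where $p,q$ are the endpoints. By (\ref{kor}), $|g_B'|\le C(|f_0'|+|B|^{-2})$. The bound for $g_B(0)$ and the pointwise bound for $g_B'$ follow from the Herglotz formula and $\int_Bu\le C|B|^\delta$.
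\end{proof}

In the situation of Lemma \ref{cover}, put $F=\varphi\prod_{B\in\mathcal B}g_B$. Split the disc according to whether $\dist(z,B)\le|B|^{\delta/2}$ or not. By (\ref{kill}) and Lemma \ref{local},
\[
\|\varphi g_B'\|\le C|B|^3|B|^{-2}+C|B|^\delta|B|^{-\delta/2}\le C|B|^{\delta/2}.
\]
Now (\ref{count}) gives $\|F'\|\le C\sqrt\kappa$ and $1\ge F(0)\ge e^{-C\sqrt\kappa}$. Thus
\begin{equation}\label{F}
\|F-1\|_\D\le C\sqrt\kappa,\qquad|F|\le1,\qquad|F|\le|f|\ \text{ a.e.\ on }\textstyle\bigcup\mathcal A .
\end{equation}

The constant does not depend on $\mathcal A$. So such an $F$ exists for an infinite family $\mathcal A$ as well. Indeed, exhaust $\mathcal A$ by finite families, and pass to a subsequence of the corresponding functions that converges weakly in $\D$, hence in $H^2$, and a.e.\ on $\T$.

\subsection{End of the proof}
Write $\langle g\rangle_Q$ for the mean of $g$ over $Q$. The sum of $|Q|^{-2}$ over the dyadic arcs containing both $x$ and $y$ is at most $C|x-y|^{-2}$. Hence
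\[
\sum|\langle g\rangle_Q-\langle g\rangle_{Q^-}|^2\le CI(g).
\]
Take $g$ from (c) with $Z=Z(f)$. Choose $1\le\beta_n\uparrow\infty$ so slowly that the numbers
\[
y_Q=\beta_{n(Q)}\big(|\langle f\rangle_Q-\langle f\rangle_{Q^-}|+|\langle g\rangle_Q-\langle g\rangle_{Q^-}|\big)
\]
are square summable. Let $Y(Q)$ be the sum of $y_R$ over $Q\subset R\ne\T$. Given a small $\kappa$, choose $M$ with $M^{-2}\sum y_Q^2\le\kappa$. Put $\psi_0=\max(1-Y/M,0)$, and let $\mathcal A$ be the family of maximal arcs with $Y\ge M$. Then $\psi_0(\T)=1$, $\psi_0$ vanishes on $\mathcal A$, and $\E(\psi_0)\le\kappa$.

Consider the infinite branches along which $Y<M$. They form a compact set in the space of branches. On this set $\langle f\rangle_Q$ converges uniformly, since the tail after depth $n$ is at most $M/\beta_n$. So the limit is a continuous function of the branch. It equals the radial limit of $f$ at the corresponding point of $\T$, because $\D\subset\mathrm{VMOA}$. That point is not in $Z(f)$, because $\langle g\rangle_Q$ stays bounded along the branch. So the limit never vanishes, and by compactness its modulus is at least some $\varepsilon\in(0,1)$.

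Therefore $|f|\ge\varepsilon$ a.e.\ outside $\bigcup\mathcal A$. The function $F$ in (\ref{F}) then satisfies $|F|\le|f|/\varepsilon$ a.e.\ on $\T$. Since $f$ is outer, the same holds in the disc, and $F\in[f]$ by (a). Letting $\kappa\to0$ we get $1\in[f]$. Theorem \ref{t4} is proved.\qed

\section{Sharpness}

We now prove Theorem \ref{t3}. The Cantor set has the same form as in Section \ref{constr}, but each kept arc carries much less of the integral of $\log^-|f|$. In this section the constants are absolute.

\subsection{One arc}
Let $\ell$ be a large integer, and let $A$ be a dyadic arc of length $r\le2^{-10\ell}$ with initial point $p$. Put $\tau=2^{-4\ell}$ and $J=\tau/r$. Let $\varphi$ be given by Lemma \ref{convert} for $\psi=\theta_{A,\ell}$, and define
\[
g_A=\varphi G,\qquad G(z)=\Big(\frac{1+r-\bar pz}{1+\tau-\bar pz}\Big)^2e^{-Jk_A(z)} .
\]
This function is analytic and nonzero in the closed disc. Also $|g_A|\le1$ there, and $|g_A|\le e^{-J}$ on $A$.

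The squared factor cancels the pole of $k_A'$, so $|G'(z)|\le C\tau|1+\tau-\bar pz|^{-2}$. Hence $\|G'\|\le C$, and the $L^2$ norm of $G'$ over $|z-p|\ge2^{-3\ell}$ is at most $C2^{-\ell}$. On the rest of the disc $|\varphi|\le2^{-\ell/12}$. Together with (\ref{theta}) this gives
\begin{equation}\label{a1}
\|g_A'\|^2\le C/\ell .
\end{equation}

The exponent of $\varphi$ has coefficients at most $1/16$, carried by the arcs containing $A$ with depth in $(\ell,3\ell]$. So by (\ref{k2}),
\begin{equation}\label{a2}
|\log g_A(z)|+|g_A'(z)|\le C2^{-\ell/2}\qquad\text{if }|z-p|\ge2^{-\ell/4}.
\end{equation}
For the same reason, $\log(1/|g_A|)$ has integral at most $C2^{-\ell}$ over $\T$, and its maximum is at most $CJ\le C2^{-\ell}/r$. The monotonicity properties of $\omega$ now give, for every arc $I$,
\begin{equation}\label{a3}
\int_I\log\frac1{|g_A|}\le C2^{-\ell}\min(1,|I|/r)\le C2^{-\ell}\frac{\omega(|I|)}{\omega(r)} .
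\end{equation}

\subsection{The induction}
Let $S_0=\T$ and $f_0=e^{-J_0}$, where $J_0$ is a large absolute constant. Suppose we have $S_{j-1}$, $J_{j-1}$, and a function $f_{j-1}$ that is analytic and nonzero in the closed disc, with $|f_{j-1}|\le1$ there and $|f_{j-1}|\le e^{-J_{j-1}}$ on $S_{j-1}$.

Fix $\varepsilon=e^{-J_{j-1}}/j$. By the assumption on $\omega$, there are arbitrarily large integers $b$ such that $r=2^{-b}$ satisfies $\omega(r)\ge r^{\varepsilon/2}$. Take such a $b$, as large as will be needed, and put $\ell=\lceil\varepsilon b\rceil$. Then $r\le2^{-10\ell}$ and $\omega(r)\ge2^{-\ell/2}$. Cut $S_{j-1}$ into $N$ dyadic cells of equal length $s$, where
\begin{equation}\label{N}
e^{J_{j-1}}\ell\le N<2e^{J_{j-1}}\ell .
\end{equation}
Keep the initial arc $A$ of length $r$ in each cell, and let $S_j$ be the union of these arcs. Put $f_j=f_{j-1}\prod g_A$ and $J_j=2^{-4\ell}/r$. For large $b$ we have $J_j\ge100(J_{j-1}+\log(1/r))$.

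For large $b$, the discs of radius $2^{-\ell/4}$ about the initial points of the cells are disjoint, and $|f_{j-1}|\le2e^{-J_{j-1}}$ in them. Also $N2^{-\ell/2}\to0$ as $b\to\infty$. So (\ref{a1})--(\ref{N}) give
\begin{gather*}
\|f_j'\|\le\|f_{j-1}'\|+Ce^{-J_{j-1}}(N/\ell)^{1/2}+CN2^{-\ell/2}\le\|f_{j-1}'\|+Ce^{-J_{j-1}/2},\\
\|f_j-f_{j-1}\|_\infty\le5e^{-J_{j-1}},\qquad\int_I\log|f_{j-1}/f_j|\le2^{-j}\omega(|I|).
\end{gather*}
Outside the discs, $|\log(f_j/f_{j-1})|\le2^{-j}$.

Hence $f=\lim f_j$ is an outer function in $\D$, continuous in the closed disc. It satisfies (\ref{mass}), and it has no zeros outside $K=\bigcap S_j$. At step $j$ we have $N/\log(1/r)\le C/j$. So $\Lambda_h(K)=0$ for $h(t)=1/\log(1/t)$, and $K$ has capacity zero.

\subsection{Non-cyclicity}
Let $F=Pf$, where $P$ is a polynomial and $\|F\|_\D\le2$. We claim that
\[
\int_{S_j}|F|^2\le e^{-J_j/2}\qquad\text{for all }j\ge0 .
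\]
This is true for large $j$, since $|f|\le e^{-J_j}$ on $S_j$. Assume it for some $j\ge1$, and use the notation of step $j$.

For a cell with initial point $p$, put $z_p=(1-2^{-5\ell})p$. Apply Lemma \ref{jensen} at $z_p$ to the arc kept in this cell. Here $\eta\ge c2^\ell/J_j$, $e\mu\le e^{-J_j/4}$ and $X\le C2^{5\ell}$. So for large $b$, independently of $P$,
\[
|F(z_p)|^2\le C2^{5\ell}\exp(-c2^\ell)\le2^{-\ell}.
\]

Let $\Gamma_p$ be the curve formed by the points $(1-s)\zeta$, with $\zeta$ in the cell, and the radial segment from $(1-s)p$ to $z_p$. Cover it by $O(\ell)$ discs with centres $y\in\Gamma_p$ and radii $(1-|y|)/4$. This can be done so that the doubled discs, taken for all cells together, have bounded overlap. The oscillation of $F$ on such a disc is at most $C$ times the $L^2$ norm of $F'$ on the doubled disc. By the Cauchy--Schwarz inequality,
\[
\sum_p\big(\operatorname{osc}_{\Gamma_p}F\big)^2\le C\ell\|F'\|^2\le C\ell .
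\]
Moreover,
\[
\int_\T|F(\zeta)-F((1-s)\zeta)|^2\le\sum|\widehat F(n)|^2\min(1,ns)\le4s .
\]
By (\ref{N}), $s\ell\le\ell/N\le e^{-J_{j-1}}$. Combining these estimates,
\[
\int_{S_{j-1}}|F|^2\le C(s\ell+2^{-\ell})\le Ce^{-J_{j-1}}\le e^{-J_{j-1}/2}.
\]
The claim follows. For $j=0$ it gives $\|F\|_2<1/2$, so $1\notin[f]$. Theorem \ref{t3} is proved.\qed

\end{document}
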